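\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb,url,enumitem}
\usepackage[a4paper,margin=2.8cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\asdim}{\operatorname{asdim}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fW}{\mathfrak{W}}
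\newcommand{\fP}{\mathfrak{P}}
\newcommand{\hG}{\widehat{\Gamma}}

\begin{document}

\title[Intermediate growth without discrete models]{Locally compact groups of intermediate growth without discrete models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct compactly generated, totally disconnected locally compact groups of intermediate growth that are not quasi-isometric to any finitely generated group. In particular they are not commable to discrete groups, which answers a question of Cornulier.

As an application, we obtain continuum many quasi-isometry classes of arc-transitive graphs of intermediate growth that contain no Cayley graph.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a totally disconnected CGLC (compactly generated, locally compact) group. It acts continuously, properly and vertex-transitively on a connected graph of finite valency, called a {\bf Cayley--Abels graph}. This graph is unique up to quasi-isometry, and its growth is, by definition, the growth of $G$. The growth is {\bf intermediate} if it is subexponential and not polynomially bounded.

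When the growth is polynomial, $G$ is {\bf compact-by-discrete}, that is, it has a compact open normal subgroup \cite{Tro,Los}. Thus a vertex-transitive graph of polynomial growth is quasi-isometric to a Cayley graph. A conjecture of Trofimov predicted the same structure under subexponential growth. It was refuted by Cornulier \cite[Theorem 1.2]{Cor}, who combined a locally compact version of the wreath product with growth estimates of Bartholdi and Erschler \cite{BE}.

The groups in Cornulier's proof contain cocompact lattices, so their large-scale geometry is still that of finitely generated groups. He asked whether a totally disconnected CGLC group of subexponential growth can fail to be commable to a discrete group \cite[Question 5.2(2)]{Cor}. Here {\bf commability} is the equivalence relation generated by continuous proper homomorphisms with cocompact image. Commable CGLC groups are quasi-isometric, so the following theorem gives a positive answer in a stronger form.

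\begin{thm}\label{main}
There exists a totally disconnected CGLC group of intermediate growth that is not quasi-isometric to any finitely generated group. Such groups form continuum many quasi-isometry classes.
\end{thm}

A graph is {\bf arc-transitive} if its automorphism group is transitive on oriented edges. The groups we construct have Cayley--Abels graphs with this property.

\begin{thm}\label{graphs}
There exist continuum many pairwise non-quasi-isometric, connected, arc-transitive graphs of finite valency and intermediate growth, none of which is quasi-isometric to a Cayley graph.
\end{thm}

The existence of a vertex-transitive graph that is not quasi-isometric to a Cayley graph was a question of Woess. Eskin, Fisher and Whyte \cite{EFW} settled it using the graphs of Diestel and Leader \cite{DL}, and Dunwoody \cite{Dun} gave an example with infinitely many ends. These graphs have exponential growth. Woess further asked for an example with unimodular automorphism group \cite{Woe}, and Deng and Ni \cite[Corollary F]{DN} recently showed that none is quasi-isometric to a Diestel--Leader graph with unequal parameters. Since subexponential growth implies unimodularity and amenability, Theorem \ref{graphs} provides such examples.

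Our graphs describe a card game. Each site holds an unordered pair of cards, and a walker moving in a finitely generated group can redistribute the cards of two sites next to him. We introduce two classes of such games. In the first, the graph has subexponential growth. In the second, it has exponential growth, and every quasi-isometry comes from a permutation of the cards and the sites; this leaves no room for a discrete group. Each class approximates the other, and the Baire category theorem produces limits with the desired features of both.

Several ingredients have precedents.
\begin{itemize}[leftmargin=*]
\item Our groups are non-discrete relatives of the lampjugglers of Genevois and Tessera \cite{GT2}, built on permutation groups of the kind considered in \cite{Wil,AGW}. The strategy of showing that quasi-isometries permute ``leaves'' and then comparing leaves comes from \cite{GT1,GT2}. See \cite{Dum} for permutational wreath products and \cite{BGT} for the use of coarse separation.
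\item Approximating groups of intermediate growth by groups of exponential growth, and conversely, goes back to Grigorchuk \cite{Gri}; see also \cite{KP}. The approximation by virtual direct powers that we use is close to \cite{BC}. The count of quasi-isometry classes follows Minasyan, Osin and Witzel \cite{MOW}.
\item Ruling out lattices through large primes and Jordan's theorem is an idea of Bader, Caprace, Gelander and Mozes \cite{BCGM}.
\end{itemize}

All our groups have an infinite discrete quotient. We do not answer the other two parts of \cite[Question 5.2]{Cor}; see Remark \ref{left}.

\medskip

\noindent{\bf Outline.}
\begin{itemize}
\item In \S\ref{cards} we define the groups and graphs, together with their limits and expansions.
\item In \S\ref{two} we introduce the two classes and prove that they have the same closure.
\item In \S\ref{rigid} we show that graphs in the second class are not quasi-isometric to finitely generated groups.
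\item In \S\ref{growth} we prove Theorems \ref{main} and \ref{graphs} and return to Trofimov's conjecture.
\end{itemize}

\section{Card games in the locally compact context}\label{cards}

Groups act on the left. If $N$ acts on $I$, we write $B\wr_IN=B^{(I)}\rtimes N$, and we omit $I$ for the action of $N$ on itself. An involution is an element of order at most 2. A {\bf $\kappa$-quasi-isometric embedding} sends points at distance $t$ to points at distance between $t/\kappa-\kappa$ and $\kappa t+\kappa$. It is a $\kappa$-quasi-isometry if moreover its image is $\kappa$-dense. We take $\kappa$ to be an integer.

\subsection{The construction}

\begin{defn}
A {\bf system} is a triple $\cS=(N,L_+,L_-)$, where $N$ is a finitely generated group and $L_\pm$ are subgroups. Its set of {\bf sites} is the disjoint union $S=N/L_+\sqcup N/L_-$, with base sites $s_+,s_-$. A {\bf link} is a pair $\{ns_+,ns_-\}$ with $n\in N$. The {\bf rows} are the connected components of the graph on $S$ whose edges are the links.

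A {\bf card} is an element of $S\times\{1,2\}$. The card $(s,i)$ is said to belong to the row of $s$. A {\bf state} is a map $\omega$ from cards to sites that sends every card into its own row, has all fibers of cardinal 2, and agrees outside a finite set with $\omega_0:(s,i)\mapsto s$. The fiber $\omega^{-1}(s)$ is the {\bf hand} of $\omega$ at $s$.
\end{defn}

Let $\Omega$ be the set of states. For $\omega,\omega'\in\Omega$, let $\Delta(\omega,\omega')$ be the finite set of sites at which their hands differ. An {\bf exchange} swaps two cards held at distinct sites of one row. Any two states are joined by finitely many exchanges along links.

Fix a finite generating tuple of $N$. The graph $\cX=\cX(\cS)$ has vertex set $\Omega\times N$ and two kinds of edges:
\begin{itemize}
\item $(\omega,n)$ is adjacent to $(\omega,n')$ if $n,n'$ are adjacent in the Cayley graph of $N$;
\item $(\omega,n)$ is adjacent to $(\omega',n)$ if $\Delta(\omega,\omega')=\{ns_+,ns_-\}$.
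\end{itemize}
It is connected and has finite valency. We call $n$ the {\bf position} of $(\omega,n)$. The {\bf leaf} of $\omega$ is $\{\omega\}\times N$; it is an isometric copy of the Cayley graph of $N$.

Let $U\simeq C_2^S$ be the compact group of permutations of the cards that preserve each hand of $\omega_0$. Let $K$ be the group generated by $U$ and the finitely supported permutations that keep every card in its row. The group $N$ acts on cards, and we set
\[G(\cS)=K\rtimes N.\]
A finitely supported permutation centralizes an open subgroup of $U$, and $N$ acts on $U$ by continuous automorphisms. Hence $G(\cS)$ has a group topology for which $U$ is a compact open subgroup \cite[Prop.\ 8.2.4]{CH}. It is generated by $U$, $N$ and the transposition of $(s_+,1)$ and $(s_-,1)$.

The formulas
\[k(\omega,n)=(\omega\circ k^{-1},n),\qquad n'(\omega,n)=(n'\circ\omega\circ n'^{-1},n'n)\qquad(k\in K,\ n'\in N)\]
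define a vertex-transitive action on $\cX$, in which $o=(\omega_0,1)$ has stabilizer $U$. So $G(\cS)$ is a totally disconnected CGLC group with Cayley--Abels graph $\cX(\cS)$. Up to quasi-isometry, the latter does not depend on the generating tuple.

\begin{rem}
When $L_+=L_-$, every row is a single link, and $G(\cS)$ is the semirestricted wreath product $\Sym(4)\wr^{C_2\times C_2}_{N/L_+}N$ of \cite{Cor}.
\end{rem}

Write $N_{\le r}$ for the ball of radius $r$ in $N$, and set $S_r=N_{\le r}\{s_+,s_-\}$.

\begin{lem}\label{metric}
\begin{enumerate}
\item\label{m1} If $\dist((\omega,n),(\omega',n'))\le r$, then $n'\in nN_{\le r}$ and $\Delta(\omega,\omega')\subset nS_r$.
\item\label{m2} For every $r$ there is $r'$ such that $\Delta(\omega,\omega')\subset nS_r$ implies $\dist((\omega,n),(\omega',n))\le r'$.
\end{enumerate}
\end{lem}
\begin{proof}
The first assertion follows from the description of the edges. For the second, transitivity reduces us to $(\omega,n)=o$. There are then finitely many possible $\omega'$, and $\cX$ is connected.
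\end{proof}

\subsection{Limits}

A {\bf marked system} is a system with a generating tuple of $N$. Marked systems $\cS_k=(N_k,L_{k,+},L_{k,-})$ {\bf converge} to $\cS$ if, for every word $w$ in the generators and all large $k$, the word $w$ is trivial in $N_k$ exactly when it is trivial in $N$, and lies in $L_{k,\pm}$ exactly when it lies in $L_\pm$. For a fixed number of generators, this defines a compact metrizable space.

We say that a system is a {\bf limit} of a class of systems if, once marked, it is the limit of suitably marked members of the class. This does not depend on the marking. Indeed, the finitely many identities expressing one generating tuple in terms of another also hold in $N_k$ for large $k$. A limit of limits of a class is again a limit of that class.

The ball of radius $r$ about $o$ in $\cX(\cS)$ involves only positions in $N_{\le r}$ and sites in $S_r$. Hence, if $\cS_k\to\cS$, the $r$-balls of $\cX(\cS_k)$ and $\cX(\cS)$ are isomorphic for large $k$.

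\subsection{Expansions}

Let $\Pi$ be a finite group, $\pi:T\to I$ an equivariant map of finite $\Pi$-sets, $t_0\in T$ and $i_0=\pi(t_0)$. Given a system $\cS$ as above, the group $N\wr_I\Pi$ acts on $T\times S$ by
\[(\varphi,p)(t,s)=\big(pt,\varphi(\pi(pt))s\big).\]

\begin{defn}
Let $N'$ be a finite index subgroup of $N\wr_I\Pi$. Assume that $N'$ is transitive on $I$, and that its stabilizer of $i_0$ maps onto $N$ by $(\varphi,p)\mapsto\varphi(i_0)$. Let $L'_\pm$ be the stabilizer of $(t_0,s_\pm)$ in $N'$. The system $(N',L'_+,L'_-)$ is called an {\bf expansion} of $\cS$. We view its sites as elements of $T\times S$.
\end{defn}

\begin{lem}\label{expand}
\begin{enumerate}
\item\label{e1} An expansion of an expansion of $\cS$ is an expansion of $\cS$.
\item\label{e2} If $\cS_k\to\cS$, then every expansion of $\cS$ is a limit of expansions of the $\cS_k$.
\item\label{e3} For $m\ge1$, the power $\cX(\cS)^m$ is quasi-isometric to $\cX(\cS')$ for some expansion $\cS'$ of $\cS$.
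\end{enumerate}
\end{lem}
\begin{proof}
(\ref{e1}) We have $(N\wr_I\Pi)\wr_{I'}\Pi'=N\wr_{I'\times I}(\Pi\wr_{I'}\Pi')$, acting on $T'\times T\times S$. Let $N''\le N'\wr_{I'}\Pi'$ define the second expansion. It has finite index in this group. It is transitive on $I'$, and its stabilizer of $i'_0$ maps onto $N'$. Hence it is transitive on $I'\times I$, and its stabilizer of $(i_0',i_0)$ maps onto $N$.

(\ref{e2}) Let $M$ be the free group on the generators, and $M'$ the inverse image of $N'$ in $M\wr_I\Pi$. It is finitely generated and transitive on $I$, and its stabilizer of $i_0$ maps onto $M$. So its image in $N_k\wr_I\Pi$ defines an expansion of $\cS_k$. An element $(\varphi,p)\in M'$ has trivial image exactly when $p=1$ and every $\varphi(i)$ is trivial in $N_k$. It fixes the base site of sign $\pm$ exactly when $pt_0=t_0$ and $\varphi(i_0)$ maps into $L_{k,\pm}$. Both conditions pass to the limit.

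(\ref{e3}) Take $T=I=\{1,\dots,m\}$ and $N'=N\wr_I\Sym(m)$. Then $G(\cS')=G(\cS)\wr_I\Sym(m)$.
\end{proof}

To construct expansions we use a version of a classical trick of B.H.\ and H.\ Neumann \cite{NN}.

\begin{lem}\label{neumann}
Let $H$ be a group generated by a subgroup $E$ and involutions $\tau_1,\dots,\tau_e$. Let $A$ be a finite group with an element $z$ of order at least $2^{e+1}$. There is an involution $g\in H^A$ such that $H'=\langle E\wr A,g\rangle$ has finite index in $H\wr A$, and $H'\cap H^A$ projects onto every factor.
\end{lem}
\begin{proof}
Set $g(z^{2^i})=\tau_i$ for $1\le i\le e$, and $g=1$ elsewhere. The functions $g_i(\alpha)=g(z^{2^i}\alpha)$ belong to $H'$ and satisfy $g_i(1)=\tau_i$, which gives the assertion on projections. For $i\ne j$, the equation $z^{2^k-2^i}=z^{2^l-2^j}$ forces $k=i$ and $l=j$. So the supports of $g_i$ and $g_j$ meet at most in $\{1\}$. The intersection $H_1$ of $H'$ with the factor indexed by $1$ is therefore a normal subgroup of $H$ containing $E$ and all $[\tau_i,\tau_j]$. Thus $H/H_1$ is finite, and $H_1^A\subset H'$.
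\end{proof}

\section{Wreath systems and product systems}\label{two}

Throughout, $A$ is the dihedral group of order $2^{17}$. It is generated by two involutions and has an element of order $2^{16}$. We denote by $\cE=(E,E_+,E_-)$ a system with $E$ finite.

\subsection{Wreath systems}

Let $\Gamma$ be the first Grigorchuk group. It acts on $\{0,1\}^{\mathbf N}$ and is generated by the involution $a$ that changes the first letter, together with
\[b=(a,c),\qquad c=(a,d),\qquad d=(1,b).\]
The group $V=\{1,b,c,d\}$ fixes $x_0=1^\infty$. Let $X$ be the orbit of $x_0$. We use the following result.

\begin{thm}[Bartholdi--Erschler {\cite[Lemma 5.1]{BE}}]\label{be}
For every finite group $B$, the group $B\wr_X\Gamma$ has subexponential growth.
\end{thm}

Given $\cE$, set $B=E\wr A$ and $B_\pm=\{\beta\in E^A:\beta(1)\in E_\pm\}$. Define
\[\cW(\cE)=(B\wr_X\Gamma,L_+,L_-),\qquad L_\pm=\{(\varphi,\gamma):\gamma x_0=x_0,\ \varphi(x_0)\in B_\pm\}.\]
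Let $\fW$ be the class of all expansions of the systems $\cW(\cE)$.

\begin{prop}\label{subexp}
If $\cS\in\fW$, then $\cX(\cS)$ has subexponential growth.
\end{prop}
\begin{proof}
Let $\cS$ be given by $N'\le(B\wr_X\Gamma)\wr_I\Pi$. Its sites lie in $T\times X\times O$, where $O=B/B_+\sqcup B/B_-$, and the two ends of a link have the same coordinates in $T\times X$. Set $D=\Sym(O\times\{1,2\})$ and consider the discrete group
\[D^{(T\times X)}\rtimes\big((B\wr_X\Gamma)\wr_I\Pi\big).\]
It has the finite index subgroup $\prod_{i\in I}(D^{\pi^{-1}(i)}\rtimes B)\wr_X\Gamma$, so it has subexponential growth by Theorem \ref{be}. Consider its subgroup generated by $N'$ and the permutations of the four cards of the base link. This subgroup acts on $\cX(\cS)$, and the orbit map of $o$ sends its $r$-ball onto a set containing the $r$-ball of $\cX(\cS)$.
\end{proof}

\subsection{Product systems}\label{prodsys}

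Given $\cE$, define
\[F_1=E*C_2^{*6},\qquad F=F_1*C_2^{*5},\qquad Q=D_\infty\times D_\infty,\]
where $C_2^{*k}$ is the free product of $k$ groups of order 2 and $D_\infty=C_2^{*2}$.

Let $Y_+,Y_-$ be two copies of $\Z$. We let $F_1$ act on $Y=Y_+\sqcup Y_-$ as follows. Identify $E/E_\pm$ with an interval of $Y_\pm$, the trivial coset being $0$, and let $E$ act trivially outside these intervals. Three of the six involutions act trivially on $Y_-$, and act on $Y_+$ by $y\mapsto-y$, by $y\mapsto1-y$ and by the transposition $(0\;1)$. The other three act in the same way with $Y_+$ and $Y_-$ interchanged.

The image of $F_1$ contains the product of the finitary alternating groups of $Y_+$ and $Y_-$. This product has no proper subgroup of finite index, so
\begin{equation}\label{alt}
\text{the image of every finite index subgroup of $F_1$ contains it.}
\end{equation}
Let $L_\pm\le F_1$ be the stabilizer of $0\in Y_\pm$, and define
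\[\cP(\cE)=(F\times Q,L_+,L_-).\]
Note that $E\cap L_\pm=E_\pm$, and that $F\times Q$ is generated by $E$ and $15$ involutions. Let $\fP$ be the class of all expansions of the systems $\cP(\cE)$.

\subsection{The approximation results}

\begin{lem}\label{wlimit}
The system $\cW(\cE)$ is a limit of expansions of $\cP(\cE)$.
\end{lem}
\begin{proof}
Consider the groups
\[\hG=\langle a,b,c,d\mid a^2,b^2,c^2,d^2,bcd,(ad)^4\rangle,\qquad \hG_B=\hG*_V(V\times B).\]
The second maps onto $B\wr_X\Gamma$, with $B$ placed at $x_0$. Define $\psi:\hG_B\to\hG_B\wr_{\{0,1\}}C_2$ by sending $a$ to the generator of $C_2$ and setting
\[\psi(b)=(a,c),\quad\psi(c)=(a,d),\quad\psi(d)=(1,b),\quad\psi(\beta)=(1,\beta)\quad(\beta\in B).\]
The relations are respected; in particular $\psi((ad)^2)=(b,b)$. The intersection of the image with $\hG_B\times\hG_B$ projects onto both factors and contains $(1,b)$ and $1\times B$. So it contains $R\times R$, where $R$ is the normal closure of $\{b\}\cup B$. As $\hG_B/R$ is a quotient of the dihedral group of order 8, the image of $\psi$ has finite index.

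Consequently, if the group $N'$ of a system $\cS'$ is given as a quotient of $\hG_B$, the image of $\hG_B$ in $N'\wr_{\{0,1\}}C_2$ defines an expansion $\Phi\cS'$, with $T=I=\{0,1\}$ and $t_0=1$. Its group is again given as a quotient of $\hG_B$, so we can iterate. The system $\Phi^k\cS'$ is obtained from the iterate
\[\psi_k:\hG_B\to\hG_B\wr_{\{0,1\}^k}\Sym(\{0,1\}^k),\]
with base point $1^k$. We call the coordinates of $\psi_k(w)$ the sections of $w$ at level $k$.

We now choose $\cS'$. Lemma \ref{neumann} gives an involution $g\in(F\times Q)^A$ such that $N'=\langle B,g\rangle\le(F\times Q)\wr A$ defines an expansion $\cS'=(N',L'_+,L'_-)$ of $\cP(\cE)$, with $T=I=A$ and $t_0=1$. We have $B\cap L'_\pm=B_\pm$. Map $\hG_B$ onto $N'$ by killing $V$, sending $a$ to $g$, and using the identity on $B$. By Lemma \ref{expand}(\ref{e1}), it remains to prove that $\Phi^k\cS'\to\cW(\cE)$.

An element of $\hG$ of length $\ell$ has sections at level 1 of length at most $(\ell+1)/2$. So, for a given element and large $k$, all its sections at level $k$ lie in $V\cup\{a\}$, and its section at $1^k$ lies in $V$. The five elements of $V\cup\{a\}$ are distinct in $\Gamma$.

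Fix $w\in\hG_B$ and write
\[w=(\gamma_1\beta_1\gamma_1^{-1})\cdots(\gamma_r\beta_r\gamma_r^{-1})\,\gamma,\qquad\gamma_j,\gamma\in\hG,\quad\beta_j\in B.\]
Let $(\varphi,\bar\gamma)$ be its image in $B\wr_X\Gamma$. Take $k$ large. Since $V$ commutes with $B$, the element $\psi_k(\gamma_j\beta_j\gamma_j^{-1})$ is the function with value $\beta_j$ at $\gamma_j(1^k)$ and value $1$ elsewhere. The distinct points among $x_0,\gamma_1x_0,\dots,\gamma_rx_0$ have distinct prefixes of length $k$. Hence $\psi_k(w)=\varphi_k\psi_k(\gamma)$, where $\varphi_k$ takes the value $\varphi(x)$ at the prefix of each such point $x$, and is trivial elsewhere.

If $\bar\gamma\ne1$, then $w$ acts nontrivially on $\{0,1\}^k$, so it is nontrivial in both groups. If $\bar\gamma=1$, then $\psi_k(\gamma)=1$. Since $B$ embeds in $N'$, the element $w$ is then trivial in the group of $\Phi^k\cS'$ exactly when $\varphi=1$.

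If $\bar\gamma x_0\ne x_0$, then $w$ moves $1^k$, so it fixes no base site in either system. If $\bar\gamma x_0=x_0$, the section of $w$ at $1^k$ lies in $\varphi(x_0)V$ and maps to $\varphi(x_0)$ in $N'$. So $w$ fixes the base site of sign $\pm$ of $\Phi^k\cS'$ exactly when $\varphi(x_0)\in B_\pm$. This proves the convergence.
\end{proof}

\begin{lem}\label{plimit}
The system $\cP(\cE)$ is a limit of $\fW$.
\end{lem}
\begin{proof}
For large $k$, the formulas of \S\ref{prodsys} also define an action of $F_1$ on two copies of $\Z/k\Z$. Let $E_k$ be the finite image of $F_1$, and let $E_{k,\pm}$ be the stabilizers of the two zeros. This gives a finite system $\cE_k$. For a fixed element of $F_1$ and large $k$, its image lies in $E_{k,\pm}$ exactly when the element lies in $L_\pm$.

Set $N=F\times Q$ and $B_k=E_k\wr A$. Define a surjection $\theta_k:N\to B_k\wr_X\Gamma$ as follows. It kills $Q$. It maps $F_1$ onto the copy of $E_k$ at the coordinate $1\in A$, in the copy of $B_k$ at $x_0$. It sends the five remaining involutions to $a,b,c$ and two generators of the copy of $A$ at $x_0$.

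The group $N$ is residually finite and $F_1$ is a retract of it, hence is closed in the profinite topology. So there is a decreasing sequence of normal finite index subgroups $M_k$ with $\bigcap M_k=1$ and $\bigcap F_1M_k=F_1$. Take $\Pi=N/M_k$ and $T=N/F_1M_k$, with $t_0$ the trivial coset, and let $I$ be a point. The image of $N$ in $(B_k\wr_X\Gamma)\times\Pi$ defines an expansion of $\cW(\cE_k)$.

For large $k$, a fixed nontrivial element of $N$ has nontrivial image, and a fixed element outside $F_1$ moves $t_0$. An element of $F_1$ fixes the base site of sign $\pm$ exactly when its image in $E_k$ lies in $E_{k,\pm}$. So these expansions converge to $\cP(\cE)$.
\end{proof}

Together with Lemma \ref{expand}(\ref{e1}),(\ref{e2}), the two lemmas give:

\begin{prop}\label{closure}
Every member of $\fW$ is a limit of $\fP$, and every member of $\fP$ is a limit of $\fW$.\qed
\end{prop}

\section{Quasi-isometric rigidity}\label{rigid}

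This section is devoted to the following result.

\begin{thm}\label{nogroup}
If $\cS\in\fP$, then $\cX(\cS)$ is not quasi-isometric to any finitely generated group.
\end{thm}

We fix an expansion $\cS$ of $\cP(\cE)$. From now on, $N\le(F\times Q)\wr_I\Pi$ denotes its group, $S$ its set of sites, and $\cX$ its graph.

\subsection{Rows, columns and bands}

Choose a free normal subgroup $F^*$ of finite index in $F$, and a finite index subgroup $Q^*\simeq\Z^2$ of $Q$, such that $N$ contains
\[N^*=(F^*\times Q^*)^I.\]
Thus $N$ is quasi-isometric to a product $\TT$ of $\nu=3|I|$ regular trees of valency at least 2. It has exponential growth, and hence so does $\cX$.

The set $\bar Y=F/L_+\sqcup F/L_-$ is partitioned into the {\bf blocks} $fY$, for $f\in F/F_1$. Distinct blocks have stabilizers with trivial intersection, because $F_1$ is a free factor of $F$.

A site is a triple $(t,u,q)\in T\times\bar Y\times Q$, and its {\bf index} is $\pi(t)$. The two ends of a link have the same $t$, the same $q$ and the same block. By (\ref{alt}), applied to $N^*$, the rows are exactly the sets $\{t\}\times fY\times\{q\}$ that meet $S$.

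For $(i,u)\in I\times\bar Y$, the {\bf column} $(i,u)$ is the set of sites of index $i$ with second coordinate $u$. It is nonempty, by the two conditions imposed on $N$ in the definition of an expansion. A {\bf band} is the infinite family of columns $(i,u)$ in which $i$ is fixed and $u$ ranges over one block. Every row lies in one band and meets each column of this band in exactly one site.

For a finite set $\Delta$ of sites, let $N_\Delta$ be its pointwise stabilizer in $N$. For a set $\mathcal C$ of columns, define $\cl(\mathcal C)$ by adding to $\mathcal C$ all columns of index $i$, for every $i$ such that $\mathcal C$ meets two distinct bands of index $i$. Thus $\cl(\mathcal C)$ is either equal to $\mathcal C$ or infinite.

\begin{lem}\label{acl}
Let $\mathcal C$ be the set of columns meeting a finite set $\Delta$ of sites. A site has a finite $N_\Delta$-orbit if and only if its column belongs to $\cl(\mathcal C)$.
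\end{lem}
\begin{proof}
We can replace $N_\Delta$ with $N_\Delta\cap N^*$. This is a product over $i\in I$, and only the $i$-th factor moves sites of index $i$.

If $\Delta$ has no site of index $i$, this factor is $F^*\times Q^*$, and all its orbits on sites of index $i$ are infinite. Otherwise it is the pointwise stabilizer in $F^*$ of $\Delta_i=\{u:(i,u)\in\mathcal C\}$. If $\Delta_i$ meets two blocks, the factor is trivial. If $\Delta_i$ lies in one block, the factor has infinite orbits on the rest of this block, by (\ref{alt}). It is then infinite and permutes the other blocks freely, so it has infinite orbits on these as well.
\end{proof}

\subsection{Leaves}

An {\bf $r$-chain} is a sequence of points with consecutive distances at most $r$. A metric space has {\bf asymptotic dimension} at most $k$ if, for every $r$, it has a coloring with $k+1$ colors whose monochromatic $r$-chains have uniformly bounded diameter.

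We use the standard properties collected in \cite{BD}. Asymptotic dimension is monotone under coarse embeddings, and the dimension of a finite union is the maximum of the dimensions. A product of $k$ trees has dimension at most $k$, and $\asdim\Z^k=k$.

We also use the Hex theorem \cite{Gal}. Color a box in $\Z^\nu$, endowed with the $\ell^\infty$-metric, with colors $0,\dots,\nu-1$, and number the axes in the same way. Then, for some $j$, a 1-chain of color $j$ joins the two faces perpendicular to the $j$-th axis. The theorem is usually stated for cubes; a box is handled by pulling the coloring back to a cube along a coordinatewise monotone 1-Lipschitz surjection.

For a site $s$, let $\cX(s,r)$ be the set of vertices $(\omega,n)$ with $s\in nS_r$.

\begin{lem}\label{walls}
We have $\asdim\cX(s,r)\le\nu-2$.
\end{lem}
\begin{proof}
The set $J=\{n:s\in nS_r\}$ is a finite union of right cosets of the stabilizer of $s$, so it lies in a bounded neighborhood of this stabilizer. The stabilizer of $s$ in $N^*$ is contained in $F^*\times(F^*\times Q^*)^{|I|-1}$. Hence $\asdim J\le\nu-2$.

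Pull back to $\cX(s,r)=\Omega\times J$ a coloring of $J$ whose monochromatic $r'$-chains have diameter at most $D$. Along a monochromatic $r'$-chain starting at $(\omega,n)$, the position stays in $nN_{\le D}$. By Lemma \ref{metric}(\ref{m1}), only hands at sites of $nS_{D+r'}$ can change. By Lemma \ref{metric}(\ref{m2}), such chains have uniformly bounded diameter.
\end{proof}

\begin{prop}\label{leaves}
For every $\kappa$ there is $C$ such that the image of every $\kappa$-quasi-isometric embedding $f:\TT\to\cX$ lies in the $C$-neighborhood of a leaf.
\end{prop}
\begin{proof}
Endow $\TT$ with the $\ell^\infty$-metric and write $f(v)=(\omega_v,n_v)$. For a site $s$, set $Z_s=f^{-1}(\cX(s,3\kappa))$. By Lemma \ref{metric}(\ref{m1}), the hand of $\omega_v$ at $s$ is constant along every 2-chain that avoids $Z_s$. By Lemma \ref{walls}, we can color $Z_s$ with colors $1,\dots,\nu-1$ so that monochromatic 2-chains have diameter at most an integer $D$. Since $N$ has two orbits on sites, $D$ can be chosen to depend only on $\kappa$. Give the color $0$ to the complement of $Z_s$.

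We claim that if $v,v'$ are at distance greater than $2D+1$ from $Z_s$, then $\omega_v$ and $\omega_{v'}$ have the same hand at $s$. The points $v,v'$ lie in a product of geodesic lines. Identify it with $\Z\times\Z^{\nu-1}$ so that $v=0$ and $v'=(\ell,w)$, with $\|w\|_\infty\le\ell$. Choose a 1-Lipschitz path $\gamma:\{0,\dots,\ell\}\to\Z^{\nu-1}$ from $0$ to $w$. Pull the coloring back along the 2-Lipschitz map
\[\{0,\dots,\ell\}\times\{0,\dots,2D+1\}^{\nu-1}\to\TT,\qquad(t,y)\mapsto(t,\gamma(t)+y).\]
Along a 1-chain of color $j\ge1$, both $t$ and $\gamma(t)+y$ vary by at most $D$, so $y$ varies by at most $2D$. Such a chain cannot join the two faces perpendicular to the $j$-th axis. The Hex theorem therefore gives a 2-chain in $\TT$, avoiding $Z_s$, from the $(2D+1)$-ball about $v$ to that about $v'$. These balls are connected and avoid $Z_s$, which proves the claim.

Set $r=\kappa(2D+5)$. If $s\notin n_vS_r$, then $v$ is at distance greater than $2D+1$ from $Z_s$. For any two sites $s,s'$, the set $\cX(s,r)\cup\cX(s',r)$ has asymptotic dimension at most $\nu-2$, so it does not contain $f(\TT)$. Hence there is $v$ with $s,s'\notin n_vS_r$.

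We can thus define $h(s)$ as the hand at $s$ of any $\omega_v$ with $s\notin n_vS_r$. The sets $h(s)$ are pairwise disjoint, and $h(s)$ consists of two cards of the row of $s$. For each $v$, they agree with the hands of $\omega_v$ outside the finite set $n_vS_r$. By counting, they cover all cards. So they are the hands of a state $\omega$, and $\Delta(\omega,\omega_v)\subset n_vS_r$ for all $v$. Lemma \ref{metric}(\ref{m2}) bounds the distance from $f(v)$ to $(\omega,n_v)$ in terms of $\kappa$.
\end{proof}

For distinct states $\omega,\omega'$, let $[\omega,\omega']$ be the set of columns meeting $\Delta(\omega,\omega')$. Let $J_r(\omega,\omega')$ be the set of $n$ such that $(\omega,n)$ is within distance $r$ of the leaf of $\omega'$. Set $\Delta=\Delta(\omega,\omega')$. By Lemma \ref{metric}, the set $J_r(\omega,\omega')$ is contained in finitely many right cosets of $N_\Delta$, and it contains any given right coset once $r$ is large.

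This has two consequences. First, $N_\Delta$ has infinite index, so no leaf lies in a bounded neighborhood of another one. Second, for $\omega',\omega''\ne\omega$, the condition
\[\text{for every $r$ there is $r'$ with }J_r(\omega,\omega'')\subset J_{r'}(\omega,\omega')\]
holds exactly when every site of $\Delta(\omega,\omega')$ has a finite orbit under $N_{\Delta(\omega,\omega'')}$. By Lemma \ref{acl}, this means that $\cl[\omega,\omega']\subset\cl[\omega,\omega'']$.

Apply Proposition \ref{leaves} to the restrictions to leaves of a quasi-isometry and of a coarse inverse. We obtain:

\begin{cor}\label{states}
Every $\kappa$-quasi-isometry $f$ of $\cX$ induces a permutation $\omega\mapsto f\omega$ of $\Omega$. It is characterized by the fact that the image of the leaf of $\omega$ is at finite Hausdorff distance from the leaf of $f\omega$. This image lies within distance $C(\kappa)$ of that leaf. Moreover, for $\omega',\omega''\ne\omega$,
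\[\cl[\omega,\omega']\subset\cl[\omega,\omega'']\iff\cl[f\omega,f\omega']\subset\cl[f\omega,f\omega''].\]
\end{cor}

\subsection{Recovering the sites and the cards}

Fix a quasi-isometry $f$ of $\cX$. The {\bf hand} $H_x(\omega)$ of a state in a column $x$ is the union of its hands at the sites of $x$. It determines these hands, since the sites of $x$ lie in distinct rows.

\begin{lem}\label{columns}
There is a permutation $\sigma$ of the set of columns, mapping bands onto bands, such that for all $x,\omega,\omega'$,
\[H_x(\omega)=H_x(\omega')\iff H_{\sigma x}(f\omega)=H_{\sigma x}(f\omega').\]
\end{lem}
\begin{proof}
{\it Step 1: a permutation for each state.} Fix $\omega$, and order the sets $\cl[\omega,\omega']$, for $\omega'\ne\omega$, by inclusion. A set $\Delta(\omega,\omega')$ never meets a row in exactly one site. So the minimal elements are the pairs of columns in a common band.

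Two distinct such pairs $P,P'$ have the least upper bound $\cl(P\cup P')$. It is realized by a 3-cycle of cards if the pairs meet, and by two exchanges otherwise. It lies above exactly three minimal elements if the pairs meet, and above two, six or infinitely many otherwise.

By Corollary \ref{states}, $f$ therefore induces a permutation of the set of pairs that preserves incidence in both directions. The infinite maximal families of pairwise incident pairs are the families of all pairs containing a given column. So there is a permutation $\sigma_\omega$ of the columns, mapping bands onto bands, such that
\begin{equation}\label{pairs}
[\omega,\omega']=\{x,y\}\quad\Longrightarrow\quad[f\omega,f\omega']=\sigma_\omega\{x,y\}.
\end{equation}
By symmetry, this pair is also $\sigma_{\omega'}\{x,y\}$. We call $\sigma_\omega(x)$ the {\bf label} of $x$ in the state $\omega$.

\smallskip
{\it Step 2: the label of a column depends only on its hand.} Let $\omega'$ be obtained from $\omega$ by an exchange between columns $x,y$, and let $z\notin\{x,y\}$. Choose $z'\notin\{x,y,z\}$ in the band of $z$. Perform the same exchange between $z$ and $z'$ on $\omega$ and on $\omega'$, obtaining $\eta$ and $\eta'$. By (\ref{pairs}), applied at $\omega$ and at $\eta$, the pair $[f\omega,f\eta]$ is disjoint from both $[f\omega,f\omega']$ and $[f\eta,f\eta']$. It is therefore contained in $[f\omega',f\eta']$. This gives $\sigma_\omega\{z,z'\}=\sigma_{\omega'}\{z,z'\}$. Varying $z'$, we get $\sigma_\omega(z)=\sigma_{\omega'}(z)$.

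Two states with the same hand in $z$ are joined by exchanges avoiding $z$. So they give $z$ the same label.

\smallskip
{\it Step 3: the labels are constant.} By the above, an exchange between $x$ and $y$ either preserves all labels or swaps those of $x$ and $y$. Suppose that the second case occurs in some state, for cards $c$ in $x$ and $c'$ in $y$. Let $z$ be a third column of the band, and let $\alpha,\beta,\gamma$ be the labels of $x,y,z$. Let $e$ be a card in $z$ from the row of $c$ and $c'$.

Every redistribution of $c,c',e$ gives $x,y,z$ the labels $\alpha,\beta,\gamma$ in some order. If $x,y,z$ receive $c,e,c'$ respectively, then $x$ has label $\alpha$. If they receive $c',e,c$, then $x$ has label $\beta$. The hand in $y$ is the same in both cases, so its label is neither $\alpha$ nor $\beta$. Thus replacing $c'$ with $e$ gives $y$ the label $\gamma$. Likewise, replacing $c$ with $e$ gives $x$ the label $\gamma$.

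Now $z$ holds two cards $e_1,e_2$ from this row. Exchange $c$ with $e_1$, and $c'$ with $e_2$. Both $x$ and $y$ get the label $\gamma$, a contradiction. Hence $\sigma=\sigma_\omega$ does not depend on $\omega$.

By (\ref{pairs}), states that differ by an exchange avoiding $x$ have images with the same hand in $\sigma x$. This proves one implication of the lemma. The other follows by considering a coarse inverse of $f$, whose permutation is $\sigma^{-1}$.
\end{proof}

\begin{prop}\label{exact}
There is a unique pair formed by a permutation of the sites and a permutation of the cards, both denoted by $f$, such that
\[(f\omega)(fc)=f(\omega(c))\qquad\text{for all states $\omega$ and cards $c$.}\]
The permutation of the sites maps rows onto rows.
\end{prop}
\begin{proof}
Fix a band; in this proof, its cards are those of its rows. For a column $x$ of the band, let $\cH_x$ be the set of all hands $H_x(\omega)$. These are the sets of cards of the band that contain exactly two cards of each of its rows and differ from $H_x(\omega_0)$ by a finite set. By Lemma \ref{columns}, $f$ induces bijections $\phi:\cH_x\to\cH_{\sigma x}$. For distinct columns $x,y$ of the band, $H\in\cH_x$ and $H'\in\cH_y$ are disjoint exactly when they occur in a common state. So $\phi$ preserves disjointness of such hands, in both directions.

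Let $H,H_1,\dots,H_k$ be hands of columns of the band, and let $y$ be a column of the band different from all of these. The union $W=\bigcup H_j$ contains finitely many cards of each row, and finitely many cards of $H_y(\omega_0)$. Hence every card of the band outside $W$ belongs to a member of $\cH_y$ disjoint from $W$. It follows that $H\subset W$ if and only if every member of $\cH_y$ disjoint from all $H_j$ is disjoint from $H$. This condition is preserved by $\phi$.

Let $\cL$ be the set of nonempty finite unions of hands of columns of the band. We have shown that $\phi$ extends to an order isomorphism, compatible with unions, from $\cL$ onto the corresponding set for the image band.

If $W\in\cL$ and $c\notin W$ is a card of the band, then $W\cup\{c\}\in\cL$: take a hand contained in $W$, and replace with $c$ one of its cards from the row of $c$. So the sets $W\cup\{c\}$ are precisely the minimal elements of $\cL$ strictly above $W$. Therefore
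\[\phi(W\cup\{c\})=\phi(W)\cup\{\tau_W(c)\},\]
where $\tau_W$ is a bijection from the complement of $W$ onto the complement of $\phi(W)$. If $W\subset W'$ and $c\notin W'$, compatibility with unions gives $\tau_W(c)=\tau_{W'}(c)$. Since $\cL$ is stable under unions, and any finite set of cards avoids some member of $\cL$, the maps $\tau_W$ glue to a bijection $\tau$ between the cards of the two bands. It satisfies $\tau(W)=\phi(W)$ for all $W\in\cL$.

Doing this for all bands gives a permutation $\tau$ of the cards. Two distinct cards belong to the same row exactly when they form the symmetric difference of two hands of one column. So $\tau$ permutes the rows. Send the site in row $\rho$ and column $x$ to the site in row $\tau\rho$ and column $\sigma x$. This gives the required pair.

For uniqueness, suppose that a pair induces the identity of $\Omega$. It preserves every set $\Delta(\omega,\omega')$, so it fixes all sites. It then preserves every hand, so it fixes all cards.
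\end{proof}

\subsection{Absence of discrete groups}

\begin{proof}[Proof of Theorem \ref{nogroup}]
Suppose that a finitely generated group $\Lambda$ is quasi-isometric to $\cX$. Transporting left translations, we get $\kappa$-quasi-isometries $f_\lambda$ of $\cX$, for $\lambda\in\Lambda$ and a fixed $\kappa$, with the following properties for some constant $C$.
\begin{itemize}
\item The map $f_{\lambda\lambda'}$ is at bounded distance from $f_\lambda f_{\lambda'}$.
\item For a given vertex $v$, only finitely many $f_\lambda(v)$, counted with $\lambda$, lie in a given bounded set.
\item For all vertices $v,v'$, some $f_\lambda(v)$ is within distance $C$ of $v'$.
\end{itemize}
By Corollary \ref{states} and Proposition \ref{exact}, $\Lambda$ acts compatibly on states, cards, sites and rows. Increasing $C$, we can assume that $f_\lambda$ maps the leaf of $\omega$ into the $C$-neighborhood of the leaf of $\lambda\omega$. Let $p(\lambda,\omega)$ be the position of $f_\lambda(\omega,1)$.

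\smallskip
{\it Step 1: locality.} For every site $s$ there is $r(s)$ such that
\begin{equation}\label{local}
\lambda s\in p(\lambda,\omega)S_{r(s)}\qquad\text{for all $\lambda$ and $\omega$.}
\end{equation}
Indeed, fix a link containing $s$, and let $\omega'$ be obtained from $\omega$ by an exchange along it. The distance from $(\omega,1)$ to $(\omega',1)$ is bounded in terms of $s$. Hence so is the distance from $f_\lambda(\omega,1)$ to each of the leaves of $\lambda\omega$ and $\lambda\omega'$. Since $\lambda s\in\Delta(\lambda\omega,\lambda\omega')$, the assertion follows from Lemma \ref{metric}(\ref{m1}).

\smallskip
{\it Step 2: a subgroup acting almost freely on states.} For each $i\in I$, choose two rows in distinct bands of index $i$. Let $\cR$ be the resulting finite set of rows. An element of $N^*$ preserving each of them is trivial, so their joint stabilizer in $N$ is finite. Let $\Lambda_1$ be their joint stabilizer in $\Lambda$.

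Pick a site $s_\rho$ in each $\rho\in\cR$. For $\lambda\in\Lambda_1$, the row $p(\lambda,\omega)^{-1}\rho$ meets $S_{r(s_\rho)}$, by (\ref{local}). So the tuple $(p(\lambda,\omega)^{-1}\rho)_{\rho\in\cR}$ takes finitely many values, and hence $p(\lambda,\omega)$ does too, for $\lambda\in\Lambda_1$ and $\omega\in\Omega$. By (\ref{local}) again, $\Lambda_1$ has finite orbits on sites. Moreover, if $\lambda\in\Lambda_1$ fixes $\omega$, then $f_\lambda(\omega,1)$ lies in a bounded set. So stabilizers of states in $\Lambda_1$ are finite.

Given $\omega$, choose $\lambda\in\Lambda$ with $f_\lambda(\omega,1)$ within distance $C$ of $o$. Then $\lambda\omega$ belongs to a fixed finite set of states. By (\ref{local}), the tuple $(\lambda\rho)_{\rho\in\cR}$ belongs to a fixed finite set, so $\lambda$ belongs to one of finitely many cosets $\lambda_j\Lambda_1$. Thus $\Lambda_1$ has finitely many orbits on $\Omega$.

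Fix an integer $\mu$ bounding both the number of these orbits and the orders of the stabilizers of states in $\Lambda_1$.

\smallskip
{\it Step 3: counting.} Let $\rho\in\cR$. It has finite $\Lambda_1$-invariant subsets $\Sigma$ of arbitrarily large cardinal $k$. The equivalence relation $\Delta(\omega,\omega')\subset\Sigma$ on $\Omega$ is $\Lambda_1$-invariant. Let $\Omega_\Sigma$ be the class of $\omega_0$, and let $D$ be the stabilizer of this class in $\Lambda_1$. We have $|\Omega_\Sigma|=(2k)!/2^k$.

The group $D$ acts on $\Omega_\Sigma$ with at most $\mu$ orbits, and with stabilizers of order at most $\mu$. So $D$ is finite, and
\[\mu!\,\frac{(2k)!}{2^k}=j\,|D|\qquad\text{for some integer $j$ with }1\le j\le\mu\cdot\mu!.\]
Take $k>\mu\cdot\mu!$. Then every prime $\ell$ with $k<\ell\le2k$ divides $|D|$.

The group $D$ permutes $\Sigma$ and the $2k$ cards of $\Sigma\times\{1,2\}$. Let $D_0$ be the group of permutations of these cards induced by the elements of $D$ that fix $\Sigma$ pointwise. If such an element preserves each hand of $\omega_0$ in $\Sigma$, it fixes $\omega_0$. Hence
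\begin{equation}\label{few}
\text{at most $\mu$ elements of $D_0$ preserve each hand of $\omega_0$ in $\Sigma$.}
\end{equation}
An element of $D$ of prime order $\ell\in(k,2k]$ fixes $\Sigma$ pointwise. As $\ell>\mu$, it does not fix $\omega_0$. So it acts nontrivially on the $2k$ cards, necessarily as an $\ell$-cycle.

Let $\ell$ and $\ell'$ be the smallest and largest primes in $(k,2k]$. The number of primes in this interval tends to infinity with $k$. So $\ell'-k$ tends to infinity, and $\ell'\ge\ell+3$ for large $k$.

Take an $\ell$-cycle and an $\ell'$-cycle in $D_0$. Their supports meet, so they generate a group that is transitive on the union $\Theta$ of the supports. This group is primitive, since it contains a cycle of prime length $\ell>|\Theta|/2$. Jordan's theorem \cite[Theorem 3.3E]{DM} states that a primitive group on $\Theta$ containing a cycle of prime length at most $|\Theta|-3$ contains $\Alt(\Theta)$. Thus $\Alt(\Theta)\subset D_0$.

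The set $\Theta$ contains at least $|\Theta|-k\ge\ell'-k$ hands of $\omega_0$. The even products of transpositions of these hands give at least $2^{\ell'-k-1}$ elements of $D_0$ preserving each hand. For large $k$, this contradicts (\ref{few}).
\end{proof}

\section{Locally compact groups of intermediate growth}\label{growth}

\subsection{The generic system}

Consider the compact space of systems marked by five involutions. Let $\cZ$ be the closure of the set of those belonging to $\fW$. It is nonempty, since $A\wr_X\Gamma$ is generated by five involutions. The relations saying that the generators are involutions persist near a marked system. So Proposition \ref{closure} shows that the members of $\fP$ marked by five involutions also form a dense subset of $\cZ$.

\begin{thm}\label{generic}
There is a comeager set of $\cS\in\cZ$ such that $\cX(\cS)$ has intermediate growth, and no power $\cX(\cS)^m$, $m\ge1$, is quasi-isometric to a finitely generated group.

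For each $m$, this set contains continuum many systems for which the graphs $\cX(\cS)^m$ are pairwise non-quasi-isometric.
\end{thm}
\begin{proof}
Let $v_\cS(r)$ be the cardinal of the $r$-ball of $\cX(\cS)$. For $j\ge1$, the set of $\cS$ such that $v_\cS(r)\le(1+1/j)^r$ for some $r\ge1$ is open. It is dense by Proposition \ref{subexp}. As $v_\cS$ is submultiplicative, the growth is subexponential on the intersection of these sets.

Fix $\kappa$ and $m$. Consider the set of $\cS$ such that $\cX(\cS)^m$ admits a $\kappa$-quasi-isometry to the Cayley graph of a group with $\kappa$ marked generators. This set is closed. Indeed, let $\cS_k\to\cS$ with all $\cS_k$ in the set. By homogeneity, we can assume that the quasi-isometries preserve base points. Along a subsequence, the marked groups converge and the quasi-isometries stabilize on every ball. Their limit is a $\kappa$-quasi-isometry from $\cX(\cS)^m$ to the limit group.

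By Theorem \ref{nogroup} and Lemma \ref{expand}(\ref{e1}),(\ref{e3}), this closed set misses $\fP$, so it is nowhere dense. The Baire category theorem gives a comeager set on which the growth is subexponential and no power is quasi-isometric to a finitely generated group. On this set the growth is not polynomial, by \cite{Tro}.

For the last assertion, fix $m$. By the same limiting argument, the set of pairs $(\cS,\cS')$ such that there is a $\kappa$-quasi-isometry from $\cX(\cS)^m$ to $\cX(\cS')^m$ is closed in $\cZ\times\cZ$. It misses the dense set of pairs in $\fW\times\fP$, since in such a pair the first graph has subexponential growth and the second has exponential growth. So quasi-isometry of the $m$-th powers is a meager relation.

The space $\cZ$ has no isolated point, as $\fW$ and $\fP$ are disjoint and both dense. Mycielski's theorem \cite[Theorem 19.1]{Kec} states that, for a meager relation on a nonempty perfect Polish space, there is a Cantor set whose distinct points are pairwise unrelated. Apply it after adding to our relation all pairs with a coordinate outside the comeager set.
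\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{graphs}]
The groups $G(\cS)$ provided by Theorem \ref{generic} with $m=1$ prove Theorem \ref{main}.

For Theorem \ref{graphs}, take $m=2^7$, and let $\cS$ range over the corresponding family. The group $G=G(\cS)$ is generated by $U$ and six involutions. By Lemma \ref{neumann}, there is an involution $g$ such that the compact open subgroup $U'=U\wr C_m$ and $g$ generate an open subgroup $G'$ of finite index in $G\wr C_m$.

Consider the graph with vertex set $G'/U'$ and edges $\{hU',hgU'\}$, for $h\in G'$. It is connected, has finite valency and is arc-transitive under $G'$. It is a Cayley--Abels graph of $G'$, hence is quasi-isometric to $\cX(\cS)^m$. These graphs have all the required properties.
\end{proof}

\subsection{Trofimov's conjecture}

Following \cite[\S5.2]{Cor}, a vertex-transitive action on a connected graph of finite valency is {\bf block-discrete} if there is an invariant partition into finite sets such that the group induced on the quotient graph has finite vertex stabilizers. Trofimov's conjecture implied that every vertex-transitive action on a graph of subexponential growth is block-discrete.

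For a block-discrete action, the induced group acts properly and transitively on the quotient graph. It is therefore finitely generated and quasi-isometric to the original graph. Theorem \ref{graphs} thus yields:

\begin{cor}
There is a connected arc-transitive graph of finite valency and subexponential growth such that no vertex-transitive action on it, or on any connected graph of finite valency quasi-isometric to it, is block-discrete.\qed
\end{cor}

In particular, the conjecture fails for actions in which a vertex stabilizer is transitive on the neighbors of the vertex, a case left open in \cite[\S5.2]{Cor}.

\begin{rem}\label{left}
The group $G(\cS)$ has the discrete quotient $N$, and the kernel $K$ is an increasing union of compact open subgroups. So our examples are elementary in the sense of Wesolek. We do not know whether a non-discrete totally disconnected CGLC group of subexponential growth can be topologically simple, or non-elementary, or non-compact without infinite discrete quotient; these are parts (1) and (3) of \cite[Question 5.2]{Cor}. Our method also leaves open Trofimov's conjecture for primitive local actions, and it gives no explicit subexponential bound on the growth.
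\end{rem}

\end{document}
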